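# Zariski closures of square-tiled surfaces and the André–Oort conjecture for strata

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Zariski closure of an arbitrary set of square-tiled surfaces of genus two. This is a case of the André–Oort conjecture of Klingler and Lerer for strata of abelian differentials. We show that the conjecture is false as stated. For period ratios of bounded degree, we prove it for all subvarieties in genus two and for all curves in every genus. As an application, the field of moduli of a reduced genus two square-tiled surface with $N$ squares has degree at least a constant times a positive power of $N$.

The main tool is a bound $O(\log N)$ for the height of such a surface.

## 1. Introduction

This paper asks which algebraic subvarieties of a stratum of abelian differentials contain many square-tiled surfaces. We answer the question in genus two, and for curves in every genus.

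**Square-tiled surfaces in genus two.** We consider differentials up to scaling, so a square-tiled surface is an algebraic point of a projectivized stratum $\mathbb P\Omega\mathcal M_g(\kappa)$. Kappes and Möller [KM] locate the arithmetic Teichmüller curves $T_{d,M,\varepsilon}$ inside the pseudo-Hilbert modular surfaces $X_{d^2}$ and count the square-tiled surfaces generating them. Square-tiled surfaces are dense in these curves and surfaces. Few other subvarieties have this property.

**Theorem 1.1.** *The Zariski closure of any set of square-tiled surfaces in $\mathbb P\Omega\mathcal M_2(2)$ or $\mathbb P\Omega\mathcal M_2(1,1)$ is a finite union of subvarieties of the following kinds:*

1. *points and the whole stratum;*
2. *arithmetic Teichmüller curves;*
3. *eigenform loci of square discriminant in $\mathbb P\Omega\mathcal M_2(1,1)$, which are open subsets of the surfaces $X_{d^2}$;*
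4. *isoperiodic curves, that is, components of the space of covers of a fixed elliptic curve;*
5. *curves that are linear in period coordinates and lie over a Shimura curve in $\mathcal A_2$.*

An example of the last kind is $y^2=x^5+tx^3+x$ with $\omega=dx/y$.

**Heights and fields of moduli.** The arithmetic input is the following theorem. We write $h^+(A)=\max(1,h_F(A))$, where $h_F$ is the stable Faltings height.

**Theorem 1.2.** *Let $f:X\to E$ be a cover of degree $N$, branched over one point, with $X$ of genus two. Let $s$ be the point of the stratum given by the pullback of the differential of $E$.*

*(a) If $j(E)$ is an algebraic integer, the Weil height of $s$ satisfies $h(s)\ll h^+(E)+\log N$.*

*(b) If $E=\mathbb C/\mathbb Z[i]$ and $f$ is reduced, then $[\mathbb Q(s):\mathbb Q]\ge cN^\delta$ with absolute constants $c,\delta>0$.*

In particular, only finitely many reduced square-tiled surfaces of genus two are defined over number fields of bounded degree. For comparison, the general bounds of Javanpeykar [Ja] for Belyi curves are polynomial in $N$, which is too weak for (b).

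**The André–Oort conjecture for strata.** Following Klingler and Lerer [KL], an algebraic point of a stratum is *arithmetic* if the ratios of its relative periods are algebraic. We call the degree of the field they generate the *period degree*. Square-tiled surfaces have period degree two. An irreducible subvariety is *bi-algebraic* if it is also algebraic in period coordinates.

Klingler and Lerer conjecture that an irreducible subvariety with a Zariski dense set of arithmetic points is bi-algebraic. The conjecture needs a correction.

**Proposition 1.3.** *The curve in $\mathbb P\Omega\mathcal M_2(2)$ given by $y^2=(x^3-1)(x^3-a)$ and $\omega=(x-1)\,dx/y$ contains infinitely many arithmetic points and is not bi-algebraic.*

The correction is to bound the period degree. For special points of Shimura varieties the analogous bound holds automatically.

**Theorem 1.4.** *Let $S$ be an irreducible subvariety of $\mathbb P\Omega\mathcal M_g(\kappa)$ containing a Zariski dense set of arithmetic points of bounded period degree. If $g=2$, or if $\dim S=1$, then $S$ is bi-algebraic.*

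We do not settle the case where $g\ge3$ and $\dim S\ge2$. In higher genus the word "bi-algebraic" cannot in general be read as "linear", by examples of Deroin and Matheus [DM].

**Earlier work.** Klingler and Lerer characterized arithmetic points and showed that bi-algebraic curves in genus two are linear. Möller [Mö] described the linear curves in genus two. Bakker and Tsimerman [BT] proved the Ax–Lindemann theorem for strata, and Benirschke [Be] studied the analogous questions in genus zero.

The Zilber–Pink conjecture has been proved for $E\times\mathrm{CM}$ points on Hodge generic curves in $\mathcal A_2$ [OA1], and announced for mixed Shimura varieties [OA2]. It applies when having a CM factor is by itself unlikely on $S$, so it overlaps with the curve case of Theorem 1.4. It does not see the differential. For instance, surfaces in $\mathbb P\Omega\mathcal M_2(2)$ have complementary dimension to the $E\times\mathrm{CM}$ curves. We use neither result.

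**Strategy of the proof.** We follow the method of Pila and Zannier, with Galois orbits bounded below by isogeny estimates as in [Ts]. Section 3 reduces the problem to a bound for the height of an arithmetic point in terms of its degree.

The difficulty is that an origami of degree $N$ may have bad reduction at every prime up to $N$. Bounding each prime separately only gives a bound of order $N$. In Section 4 we instead play two product formulas against each other, one for the discriminant and one for $\omega$. The finite places then cancel with room to spare.

What remains comes from long cylinders at the archimedean places. We control these with a Wronskian of theta functions along the elliptic curve. Section 5 completes the genus two case, and Section 6 treats curves using positivity of the Hodge bundle.

## 2. Arithmetic points

In this section we collect the known estimates and use them to describe an arithmetic point by small data. We then give the counterexample.

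### 2.1. Period coordinates and heights

Let $\mathcal S$ be a component of the finite cover of the stratum on which the zeros $z_1,\dots,z_n$ are labelled and a level $4$ structure is chosen. It suffices to prove our statements on $\mathcal S$. We fix a number field $k$ over which $\mathcal S$ and the subvariety under discussion are defined. This is possible because a subvariety with dense algebraic points is defined over $\overline{\mathbb Q}$.

Relative periods give local biholomorphisms from $\mathcal S$ to $\mathbb P^m$, where $m=2g+n-2$. For irreducible $S$, let $\Pi(S)\subset\mathbb P^m$ be the Zariski closure of the image of a local branch. It is invariant under the monodromy of $S$. The variety $S$ is bi-algebraic if and only if $\dim\Pi(S)=\dim S$.

**Theorem 2.1** ([BT]). *If an irreducible analytic germ in $\mathcal S$ is algebraic in a period chart, then its Zariski closure is bi-algebraic.*

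For $s=(X,[\omega])\in\mathcal S(\overline{\mathbb Q})$, let $D(s)=[k(s):k]$. Let $h(s)\ge1$ be an ample Weil height, and let $(J,\Theta)$ be the Jacobian of $X$. The standard comparisons [Pa], [Si] give
$$h^+(J)+\sum_i\hat h(z_i-z_1)\ll h(s).\tag{1}$$
For $g=2$ the reverse inequality also holds, since $s\mapsto(J,z_n-z_1)$ is quasi-finite.

Sums $\sum_v$ over the places of a number field $K$ carry the weights $[K_v:\mathbb Q_v]/[K:\mathbb Q]$. For a polarized complex abelian variety, $\rho$ denotes the length of the shortest non-zero period.

### 2.2. Estimates for abelian varieties

**Theorem 2.2.** *Let $A$ be a polarized abelian variety over a number field $K$, with all its endomorphisms defined over $K$. Put $T=[K:\mathbb Q]\cdot\deg A\cdot h^+(A)$. The constants below depend only on $\dim A$, $l$ and $\epsilon$.*

*(a) ([MW], [GR2]) $\operatorname{End}A$ has a $\mathbb Z$-basis of Rosati norm at most $cT^c$. Every simple factor of $A$ is isogenous to an abelian subvariety of degree at most $cT^c$.*

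*(b) ([GR3], [Ma]) The lattice of relations among $l$ points of $A(K)$ of Néron–Tate height at most $H\ge1$ has a basis with entries at most $c(TH)^c$.*

*(c) ([GR1]) If the polarization is principal, then $\sum_{v\mid\infty}\rho(A_v)^{-2}\le c\,h^+(A)$.*

*(d) (see [GR1]) An abelian subvariety $B$ has $h_F(B)\le h_F(A)+c\log(2\deg B)$. An isogeny of degree $e$ changes $h_F$ by at most $\frac12\log e$.*

*(e) ([Ts], combined with (d)) If $A$ is simple and has CM, then $h_F(A)\le c\,|\operatorname{disc}\operatorname{End}A|^\epsilon$ for every $\epsilon>0$.*

### 2.3. The structure of arithmetic points

Let $s$ be arithmetic. By the characterization in [KL], there are a simple abelian variety $B$ with CM by a field $F$, an embedding $\sigma$ of $F$, and a $\sigma$-eigenform $\eta$ on $B$ such that
$$\omega\in\sum_{f\in\Lambda}\mathbb C\,f^*\eta,\qquad \Lambda=\{f\in\operatorname{Hom}(J,B): f(z_i-z_1)=0\text{ for all }i\}.$$
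Put $T(s)=D(s)h(s)$. We call a quantity *small* if it is at most $cT(s)^c$, with $c$ independent of $s$.

**Lemma 2.3.** *One can choose $B\subset J$ so that $\deg B$, $\operatorname{disc}\operatorname{End}B$ and the Rosati norms of a $\mathbb Z$-basis of $\Lambda$ are small. Moreover $h^+(B)\ll T(s)^{1/2}$.*

*Proof.* Because of the level structure, all endomorphisms of $J$ are defined over $k(s)$. Theorem 2.2(a) and (1) provide $B$ of small degree. Applying (d), (a) and (e) to $B$ bounds its discriminant and its height.

The norm endomorphism $N_B$ is small, and $N_B\operatorname{End}J$ has finite index in $\operatorname{Hom}(J,B)$. Hence $\operatorname{Hom}(J,B)$ has a small basis $u_1,\dots,u_l$. Now $\Lambda$ is the lattice of relations among the points $(u_j(z_i-z_1))_i\in J^{n-1}$. These have small height by (1), so (b) applies. ∎

### 2.4. The counterexample

*Proof of Proposition 1.3.* After rescaling, the family becomes
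$$y^2=(x^3-\alpha^3)(x^3-\alpha^{-3}),\qquad \omega=(x-\alpha)\,dx/y.$$
Let $\zeta$ be a primitive cube root of unity. The automorphisms $x\mapsto\zeta x$ and $\jmath:(x,y)\mapsto(1/x,y/x^3)$ generate a group $S_3$ acting irreducibly on holomorphic forms. Hence $J$ is isogenous to a square $E_\alpha^2$.

The family degenerates at $\alpha=1$, so $E_\alpha$ is not isotrivial and has CM for infinitely many algebraic $\alpha$. For these values, all periods of $\omega$ are algebraic multiples of one period of $E_\alpha$. The corresponding points are arithmetic.

The class $u$ of $dx/y$ lies in a flat two-dimensional eigenspace of $x\mapsto \zeta x$, and $\jmath^*$ maps this eigenspace to the other one. The class of $\omega$ is $-\jmath^*u-\alpha u$. So both $\alpha$ and $[u]$ are rational functions of the period point.

If the curve were bi-algebraic, $[u]$ would be an algebraic function of $\alpha$. But $[u]$ determines the Hodge structure of a non-isotrivial family, so it has infinitely many branches. ∎

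## 3. Counting Galois conjugates

The following statement holds in every stratum.

**Proposition 3.1.** *Fix $S\subset\mathcal S$ and $c_0>0$. Among the arithmetic points $s\in S$ of period degree at most $c_0$ with $h(s)\le c_0D(s)$, all but finitely many have a conjugate over $k$ that lies on a bi-algebraic subvariety of $S$ of positive dimension.*

*Proof.* By Northcott's theorem we may assume that $D=D(s)$ is large. Small quantities are now at most $cD^c$.

*A fundamental set.* Consider the covering space of $\mathcal S(\mathbb C)$ parametrizing bases $\gamma_0,\dots,\gamma_m$ of relative homology that consist of a symplectic basis and of classes with boundaries $z_i-z_1$. Let $\mathcal F$ be the subset defined by two conditions:

- the period matrix is Siegel reduced;
- the integrals over the relative classes have real coordinates in $[0,1)$ with respect to the symplectic basis.

The set $\mathcal F$ surjects onto $\mathcal S$. By [PS], this projection and the period map $\operatorname{per}:\mathcal F\to\mathbb P^m$ are definable in $\mathbb R_{\mathrm{an,exp}}$. By Theorem 2.2(c), over any conjugate of $s$ the vectors $\int_{\gamma_l}\in\operatorname{Lie}J$ have small norm.

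*The period point.* Choose a small $F$-basis $f_1,\dots,f_r\in\Lambda$ of $\Lambda\otimes\mathbb Q$, and write $\omega=\sum y_jf_j^*\eta$. The classes $f_{j*}\gamma_l\in H_1(B,\mathbb Z)$ have small norm. Let $b$ be a non-zero one. Since $H_1(B,\mathbb Q)$ is a line over $F$, we have $f_{j*}\gamma_l=a_{lj}b$ with $a_{lj}\in F$. The period point of $s$ is $[Ay]$, where $A=(\sigma a_{lj})$.

The $a_{lj}$ have small multiplicative height. To see this, let $Q$ be the Riemann form of $B$. Define $\langle x,x'\rangle\in F$ by
$$\operatorname{Tr}(\beta\langle x,x'\rangle)=Q(\beta x,x')\qquad(\beta\in F).$$
For integral classes, $\langle x,x'\rangle$ lies in the dual lattice of $\operatorname{End}B$, so its denominator is small. Its conjugates are $O(\|x\|\|x'\|)$. The claim follows from $a_{lj}=\langle f_{j*}\gamma_l,b\rangle/\langle b,b\rangle$.

*Conjugates.* The matrix $A$ has rank $r$. Hence $[y]$ is defined over the field generated by $\sigma(F)$ and the period ratios, which has bounded degree. The automorphisms of $\overline{\mathbb Q}$ fixing this field and $k$ produce $\gg D$ conjugates of $s$.

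The previous step applies to each of these conjugates *with the same $y$*. So the definable set
$$\{(A,x): x\in\mathcal F\text{ lies over }S,\ \operatorname{per}(x)=[Ay]\},$$
which depends on the parameter $y$, contains points with $\gg D$ distinct values of $x$. At these points $A$ is algebraic of bounded degree and of height at most $cD^c$.

*Counting.* The counting theorem [HP, Corollary 7.2] is uniform in parameters. For large $D$ it gives a continuous path $(A(t),x(t))$ in this set, real analytic for $0<t<1$. The path $A(t)$ is semi-algebraic, $x(t)$ is not constant, and $x(0)$ lies over a conjugate of $s$.

The points $\operatorname{per}(x(t))$ lie on a complex algebraic curve. An irreducible component of the preimage of that curve contains the path, and therefore lies over $S$. Theorem 2.1 concludes the proof. ∎

## 4. Heights of genus two origamis

In this section we prove Theorem 1.2(a). We first state the local estimates and deduce the theorem, and then prove the estimates.

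### 4.1. Local contributions

Write $X$ as
$$y^2=\prod_{i=1}^\nu(x-e_i),\qquad dx/y=\omega=f^*\eta,$$
with $\nu=5$ for a double zero and $\nu=6$ for two simple zeros. The zeros of $\omega$ lie over $x=\infty$, and we assume that $f$ maps them to $0$.

Let $K$ be a number field over which everything is defined and $E$ has good reduction. For each place $v$ put
$$R_v=\max_{i,j}|e_i-e_j|_v,\qquad \Delta_v=\sum_{i\ne j}\log\frac{R_v}{|e_i-e_j|_v}.$$
The height $\mathbf h=\sum_v\log R_v$ satisfies $\mathbf h+1\asymp h(s)$. The product formula gives
$$\sum_v\Delta_v=\nu(\nu-1)\,\mathbf h.\tag{2}$$

At a finite place we use clusters, as in [DDMM]. A *cluster* is a set of at least two roots cut out by a disc. The *depth* $\delta_{\mathfrak s}$ of a proper cluster $\mathfrak s$ is the logarithm of the diameter of the next larger cluster divided by the diameter of $\mathfrak s$. With sums over proper clusters, we have
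$$\Delta_v=\sum_{\mathfrak s}|\mathfrak s|(|\mathfrak s|-1)\,\delta_{\mathfrak s},$$
and we define
$$w_v=\max_{\mathfrak t}\sum_{\mathfrak s\supseteq\mathfrak t}\Big(\frac{|\mathfrak s|}2-1\Big)\delta_{\mathfrak s}.$$
Let $\|\eta\|_v$ be the Néron norm at finite places and the $L^2$-norm at infinite places. Then $\sum_v\log\|\eta\|_v=-h_F(E)+O(1)$.

**Lemma 4.1.** *Let $v$ lie over the prime $p$.*

*(a) $w_v\le(\frac\nu2-1)\log R_v+\log\|\eta\|_v-\log|4|_v$.*

*(b) A cluster of two roots has depth at most $-\log|16|_v$.*

*(c) If there are two disjoint clusters of three roots, then $p\le N$, and one of them has depth at most $-\log|4|_v+\frac{2\log p}{p-1}$.*

At an archimedean place, let $\mu_v$ be the maximum of $\|\gamma\|^{-2}$ over the periods $\gamma$ of $J_v$ with $f_*\gamma\ne0$.

**Lemma 4.2.** *For $v\mid\infty$ we have $\Delta_v\ll\log N+\rho(E_v)^{-2}+\mu_v$.*

**Proposition 4.3.** *For every $\epsilon>0$ there are $d_0$ and $c$ with the following property. If a principally polarized abelian surface $(J,\Theta)$ over a number field contains an elliptic curve $E_0$ of degree $d=\Theta\cdot E_0>d_0$, then*
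$$\sum_{v\mid\infty}\rho(J_v)^{-2}\le\epsilon\,h^+(J)+c\,\big(h^+(E_0)+\log d\big).$$

*Proof of Theorem 1.2(a).* At an archimedean place, integrating $|\omega|^2$ over $|x-e_1|\le R_v$ gives $\sqrt N\,\|\eta\|_v\gg R_v^{1-\nu/2}$. Summing Lemma 4.1(a), and using that $h_F(E)$ is bounded below, we obtain
$$\sum_{v\nmid\infty}w_v\le\Big(\frac\nu2-1\Big)\mathbf h+O(\log N).\tag{3}$$

For clusters of size $3$, $4$ and $5$, the ratio of $|\mathfrak s|(|\mathfrak s|-1)$ to $|\mathfrak s|/2-1$ is $12$, $12$ and $40/3$. Put $C=12$ if $\nu=5$ and $C=40/3$ if $\nu=6$.

Clusters of size at least three are nested, except in the situation of Lemma 4.1(c). In that case we set aside the shallower one. By parts (b) and (c), the clusters of size two and the clusters set aside contribute in total
$$O\Big(1+\sum_{p\le N}\frac{\log p}{p-1}\Big)=O(\log N).$$
Therefore
$$\sum_{v\nmid\infty}\Delta_v\le C\sum_{v\nmid\infty}w_v+O(\log N).$$

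The number $C(\nu/2-1)$ equals $18$ or $80/3$, while $\nu(\nu-1)$ equals $20$ or $30$. So (2) and (3) give
$$2\mathbf h\le\sum_{v\mid\infty}\Delta_v+O(\log N).$$
By Lemma 4.2 and Theorem 2.2(c),
$$h(s)\ll\log N+h^+(E)+\sum_{v\mid\infty}\mu_v.\tag{4}$$

Let $E_0=f^*E\subset J$. It has degree $d\le N$, and $h^+(E_0)\le h^+(E)+\log N$. We have $\mu_v\le\rho(J_v)^{-2}$ and $h^+(J)\ll h(s)$. Fix $\epsilon$ small compared with the constants in (1) and (4). If $d>d_0$, Proposition 4.3 then finishes the proof.

If $d\le d_0$, the norm endomorphism of $E_0$ maps each $\gamma$ with $f_*\gamma\ne0$ to a non-zero period of $E_0$. This gives $\mu_v\le d\,\rho(E_{0,v})^{-2}$, where $E_0$ carries its principal polarization. Now Theorem 2.2(c) finishes the proof. ∎

### 4.2. Finite places

We work over $\mathbb C_v$ and use two facts. First, $(1+t)^{\pm1/2}$ has integral coefficients as a power series in $t/4$.

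Second, an analytic map from an open disc or annulus to $E$ has its image in one residue disc. Indeed, by Lüroth's theorem the image misses the Berkovich point with residue curve of genus one, and the image is connected. On a residue disc, $\eta$ is the differential of a multiple of the formal logarithm. Integration on annuli is used in a similar way in [St].

*Proof of Lemma 4.1.* (a) Let $\mathfrak t$ be a cluster of diameter $r$. Choose $x_0$ at distance exactly $r$ from all its roots. Then
$$\log\frac r{|y(x_0)|}=\sum_{\mathfrak s\supseteq\mathfrak t}\Big(\frac{|\mathfrak s|}2-1\Big)\delta_{\mathfrak s}-\Big(\frac\nu2-1\Big)\log R_v.$$
The disc $|x-x_0|<|4|r$ lifts to $X$, and $f$ maps the lift to a residue disc. Cauchy's estimate gives $|y(x_0)|^{-1}\le\|\eta\|_v/(|4|r)$, which proves (a).

(b) If the cluster $\{e_1,e_2\}$ is deeper, then the annulus
$$|e_1-e_2|/|4|<|x-e_1|<|4|\min_{j\ge3}|e_1-e_j|$$
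is non-empty and lifts to $X$. On it, $\omega$ is a non-zero constant times $(1+u)\,dx/(x-e_1)$ with $|u|<1$. So $\omega$ has a non-zero residue. This contradicts its exactness.

(c) Let the clusters be $\{e_1,e_2,e_3\}$ and $\{e_4,e_5,e_6\}$, normalized so that $e_1=0$ and $e_4=1$.

If $p>N$, then $p$ is odd and prime to the order of the monodromy group of $f$. So $X$ has potentially good reduction [SGA1, Exposé XIII], and all cross-ratios of the $e_i$ are units. This fails for the cross-ratio of $e_1,e_2,e_4,e_5$. Hence $p\le N$.

Let $r$ be the larger of the two diameters, and suppose that $r'=r/|4|<|p|^{2/(p-1)}$. The substitution $x=w^2/(w^2-1)$ defines a map from the annulus $r'<|w|^2<1/r'$ to $X$. It sends $w=\pm1$ to the two zeros of $\omega$. We have $\omega=-2(1-w^{-2})\,U\,dw$, where
$$U=\prod_{i=2,3}\big(1-e_i(1-w^{-2})\big)^{-1/2}\prod_{i=5,6}\big(1-(e_i-1)(w^2-1)\big)^{-1/2}.$$
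The coefficient of $w^{2j}$ in $U$ has absolute value at most $r'^{|j|}$, and the constant term is within $r'$ of $1$. Hence $(1-w^{-2})U\,dw$ has an odd primitive
$$G=\sum_{l\text{ odd}}\frac{a_l}{l}\,w^l,\qquad |a_{\pm1}\mp1|\le r',\qquad |a_{\pm l}|\le r'^{(l-1)/2}\quad(l\ge3).$$

For odd $p$ we have $|l|_v\ge|p|^{(l-1)/(p-1)}$, and for $p=2$ we have $|l|_v=1$. In both cases $|G(1)-2|<|2|$, so $G(1)\ne G(-1)$.

On the other hand, up to an additive constant $G$ is a multiple of the formal logarithm of $f$. Since $f$ vanishes at both zeros of $\omega$, we get $G(1)=G(-1)$. This contradiction proves (c). ∎

### 4.3. Archimedean places

*Proof of Lemma 4.2.* Scale so that $R_v=1$. Let $r_0=|e_1-e_2|$ be the least distance between two roots, and let $r=\min_{j\ge3}|e_1-e_j|$. Then $\Delta_v\le30\log(1/r_0)$. We bound $1/r$ and $r/r_0$ separately.

Let $\ell$ be the length of the shortest period of $\eta$. The open flat balls of radius $\ell/2$ about the zeros of $\omega$ are disjoint embedded cones. They are permuted by the hyperelliptic involution. So their image in the $x$-sphere is a topological disc that contains $\infty$ and no root.

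Projecting the roots to a diameter shows that some straight line has roots on both sides and has distance at least $1/10$ from all of them. This line has bounded $|\omega|$-length. Together with $\infty$ it forms a Jordan curve, which cannot stay inside the disc just described. Hence $\ell\ll1$.

The area of $X$ is $N\ell^2\rho(E_v)^{-2}$. The region $|x-e_1|\le r$ alone has area $\gg1/r$. Therefore $1/r\ll N\rho(E_v)^{-2}$.

Next fix a large absolute constant $C'$, and suppose that $r/r_0>C'^2$. The annulus $C'r_0<|x-e_1|<r/C'$ lifts to $X$. On it $\omega$ is close to a constant multiple of $dx/(x-e_1)$, so its core curve $\gamma$ has $f_*\gamma\neq0$. By the length–area inequality, the modulus of the annulus is $O(\|\gamma\|^{-2})$. Thus $\log(r/r_0)\ll1+\mu_v$. ∎

### 4.4. Theta functions along an elliptic curve

*Proof of Proposition 4.3.* We use Bost's slope method [Bo]. Fix a large even integer $q$. Take $\Theta$ symmetric and put $W=H^0(J,q\Theta)$, a space of dimension $q^2$. Assume that $d>2q$. Constants $c_q$ depend only on $q$.

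*A zero estimate.* Let $Z$ be the divisor of a non-zero element of $W$. It has at most $2q$ components $Z_i$, counted with multiplicity. Each satisfies $Z_i\cdot\Theta\le2q$, and so $Z_i^2\le2q^2$ by the Hodge index theorem. No $Z_i$ is a translate of $E_0$.

Let $\partial$ be a non-zero invariant vector field tangent to $E_0$, and let $\theta_i$ be a local equation of $Z_i$. Then $\partial\theta_i$ defines a non-zero section of $\mathcal O(Z_i)|_{Z_i}$. Restricting to $E_0$ gives
$$\operatorname{ord}_0(\theta_i|_{E_0})-1\le\dim\mathcal O_{J,0}/(\theta_i,\partial\theta_i)\le Z_i^2.$$

So restriction to $E_0$ is injective on $W$. The vanishing orders at $0$ form a sequence $t_1<\dots<t_{q^2}\le c_q$. Taking leading coefficients defines an isomorphism
$$\Phi:\det W\to\Omega(E_0)^{\otimes t},\qquad t=\sum t_j,$$
where $\Omega(E_0)$ is the cotangent line of $E_0$ at $0$.

*Integral structures.* After a field extension, a Moret-Bailly model gives $W$ the structure of a hermitian lattice. Its Arakelov degree is $-\frac{q^2}2h_F(J)+O_q(1)$, and the fibre of $q\Theta$ at $0$ is the trivial hermitian line [Bo, §4].

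Give $\Omega(E_0)$ its Néron lattice and the metric induced by $\Theta$. Its degree is $h_F(E_0)+\frac12\log d+O(1)$. The inclusion $E_0\subset J$ extends to the identity components of the Néron models. Hence $\|\Phi\|_v\le1$ at every finite place.

*Archimedean norms.* Let $\tau$ be a reduced period matrix of $J_v$, with imaginary part $Y$. Put $y_v=Y_{22}$, so that $\rho(J_v)^{-2}\ll y_v$. An orthonormal basis of $W$ is
$$\theta_a(z)=\det(2qY)^{1/4}\sum_{u\in\mathbb Z^2+a}\exp\big(\pi i q\,u\tau u^{T}+2\pi iq\,u\cdot z\big),\qquad a\in\tfrac1q\mathbb Z^2/\mathbb Z^2.$$
Normalize $\partial$ to be a unit vector $\xi$. Then $\|\Phi\|_v=|\det(\partial^{t_j}\theta_a(0)/t_j!)|$.

We have $|u\cdot\xi|^2\le uYu^T$. Since $Y$ is reduced, we also have $uYu^T\ge\frac12(Y_{11}u_1^2+y_vu_2^2)$ and $y_v\ge Y_{11}\ge\sqrt3/2$. Using half of the exponential decay to absorb the derivatives gives
$$|\partial^{t_j}\theta_a(0)|\le c_q\,y_v^{1/2}\exp\Big(-\frac\pi4\,q\,y_v\operatorname{dist}(a_2,\mathbb Z)^2\Big).$$
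As $\sum_a\operatorname{dist}(a_2,\mathbb Z)^2\ge q^2/12$, it follows that
$$\log\|\Phi\|_v\le-\frac{q^3}{20}\,y_v+c_q.$$

*Conclusion.* The degree of $\det W$ equals the degree of $\Omega(E_0)^{\otimes t}$ plus $\sum_v\log\|\Phi\|_v$. Therefore
$$\sum_{v\mid\infty}y_v\le\frac{10}q\,h_F(J)+c_q\big(h^+(E_0)+\log d\big).$$
Taking $q$ large proves the proposition. ∎

## 5. Special subvarieties in genus two

Throughout this section $g=2$. We bound the height of every arithmetic point, classify the bi-algebraic subvarieties, and then combine the two.

### 5.1. Heights and degrees of arithmetic points

**Proposition 5.1.** *Every arithmetic point satisfies $h(s)\ll D(s)$.*

*Proof.* Let $r$ be the rank of $\Lambda$ over $F$. Suppose first that $r=\dim B=1$. A small non-zero element of $\Lambda$ gives a cover $X\to B$ of small degree. It is branched over one point and defines $s$. Since $B$ has CM, Theorem 1.2(a) and Lemma 2.3 give $h(s)\ll T(s)^{1/2}$.

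In all other cases $r\dim B=2$. A small $F$-basis of $\Lambda$ then gives an isogeny $J\to B^r$ of small degree, and $z_n-z_1$ is a torsion point of $J$. The converse of (1) gives $h(s)\ll h^+(J)\ll T(s)^{1/2}$.

In both cases the claim follows from $T(s)=D(s)h(s)$. ∎

*Proof of Theorem 1.2(b).* By Proposition 5.1, small quantities are polynomial in $D=D(s)$. The curve $B$ has an isogeny to $E$ whose degree is the conductor of $\operatorname{End}B$, which is small. Hence the $\mathbb Z[i]$-module
$$\Lambda_E=\{u\in\operatorname{Hom}(J,E):u(z_n-z_1)=0\}$$
has a basis of small degree. Since $f$ is reduced, it is a primitive element of $\Lambda_E$. If the rank is one, $N$ is small and we are done.

Otherwise $f=af_1+bf_2$, with $a,b\in\mathbb Z[i]$ coprime and $(f_1,f_2):J\to E^2$ an isogeny of small degree $e$. The converse of (1) gives $h(s)\ll1+\log e$.

We estimate the Arakelov degree of the line $[\omega]$ in the Hodge bundle of $J$ in two ways. First, pull back $f^*\eta$ by the isogeny $E^2\to J$ whose composite with $(f_1,f_2)$ is multiplication by $e$. This shows $\|f^*\eta\|_v\ge|e|_v\|\eta\|_v$ at finite places. At infinite places, $\|f^*\eta\|_v=\sqrt N\|\eta\|_v$. So the degree is at most $-\frac12\log N+\log e+O(1)$.

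Second, the lines $[\omega]$ extend to a line subbundle of the Hodge bundle on a proper integral model of $\mathcal S$. The Hodge metric has logarithmic growth. So the degree is at least $-O(h(s))$.

Together these give $\log N\ll1+\log e\ll1+\log D$. ∎

### 5.2. Bi-algebraic subvarieties

For curves, the linearity in the next statement is due to [KL]. We include a proof because we also need countability and the higher-dimensional cases.

**Proposition 5.2.** *A bi-algebraic subvariety of positive dimension is linear. It is a stratum, an eigenform locus in $\mathbb P\Omega\mathcal M_2(1,1)$, a Teichmüller curve, an isoperiodic curve of covers of a fixed elliptic curve, or a curve over a Shimura curve. Apart from the isoperiodic curves, there are only countably many.*

*Proof.* Let $S$ be bi-algebraic, with image $Y$ in $\mathcal M_2$. Let $G$ be the connected algebraic monodromy group on relative cohomology, and let $U$ be the kernel of its action $\bar G$ on $H^1(X)$. Write $\Pi=\Pi(S)$, and let $\bar\Pi\subset\mathbb P^3$ be the closure of the absolute periods.

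*Positive-dimensional fibres.* Suppose that $S\to Y$ has fibres of positive dimension. Moving a zero around loops in $X$ changes the relative period by twice an arbitrary absolute period. So $\Pi$ is a cone over $\bar\Pi$, and $\dim\bar\Pi=\dim Y$.

But $\bar\Pi$ contains the Lagrangian lines $\mathbb PH^{1,0}(X)$, which form a family of dimension $\dim Y$. This is impossible if $\dim Y\le1$. If $\dim Y=2$, then $\bar\Pi$ would be a plane, and a plane contains only a pencil of Lagrangian lines. Hence $S$ is the stratum.

From now on $\dim S=\dim Y$. By the classification of weakly special subvarieties of $\mathcal A_2$, the group $\bar G$ over $\mathbb C$ is one of the following:

- $\mathrm{Sp}_4$;
- $\mathrm{SL}_2\times\mathrm{SL}_2$, with $Y$ in a Humbert surface;
- $\mathrm{SL}_2\times1$, with $\dim Y=1$ and a constant elliptic factor;
- $\mathrm{SL}_2$ acting on the first factor of $\mathbb C^2\otimes\mathbb C^2$, with $Y$ a Shimura curve.

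*The symplectic group.* Here $\bar\Pi=\mathbb P^3$, so $\dim S=3$. In the stratum $(2)$ we are done. In the stratum $(1,1)$ we must have $U=0$, since otherwise $\Pi=\mathbb P^4$. The only $G$-invariant hypersurface is then a rational hyperplane. This would make $S$ a three-dimensional $\mathrm{GL}_2^+(\mathbb R)$-invariant subvariety, and there is none in this stratum by [Mc].

*The other groups.* Orbits of vectors with two non-zero components have dimension $3$ for $\mathrm{SL}_2\times\mathrm{SL}_2$ and dimension $2$ for $\mathrm{SL}_2\times1$. As $\dim\bar\Pi\le\dim Y$, in both cases $\omega$ is an eigenform. In the last case, the same inequality forces $\bar\Pi=\mathbb P(\mathbb C^2\otimes y)$ for some $y$.

If $\dim S=2$, then $S$ is therefore an eigenform locus in the stratum $(1,1)$. If $\bar\Pi$ is a point, then $S$ is an isoperiodic curve.

Otherwise $\Pi$ is a curve that is finite over the line $\bar\Pi$. Then $U$ acts trivially on the space of relative classes lying over that line. So $G$ acts on this space through $\mathrm{SL}_2$, and $\Pi$ is the unique invariant line. If $\omega$ is an eigenform, this line is real and $S$ is a Teichmüller curve. If not, $S$ lies over a Shimura curve.

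*Countability.* Only the last kind needs an argument, and only in the stratum $(1,1)$. Fix the Shimura curve $Y$. If $U\ne0$, then $\mathbb C^2\otimes y$ annihilates a non-zero rational homology class. This leaves countably many $y$, and so countably many $S$.

If $U=0$, then $z_2-z_1$ is torsion along $S$ by [An], because the family has no fixed part. For each order, the torsion locus is finite over $Y$. ∎

**Proposition 5.3.** *Let $S$ be a subvariety defined over $k$. The union $S_1$ of its bi-algebraic subvarieties of positive dimension is a finite union of such subvarieties, and is defined over $k$.*

*Proof.* On the unprojectivized stratum, straight lines in period coordinates are the geodesics of the Gauss–Manin connection. This connection is algebraic and defined over $k$.

The germ of a line lies in $S$ if and only if all iterated derivatives of the equations of $S$ along it vanish. This defines a Zariski closed subset of the projectivized tangent bundle of $\mathcal S$. Its image in $\mathcal S$ is closed and defined over $k$. By Theorem 2.1 and Proposition 5.2, this image is $S_1$.

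Each isoperiodic curve in $S$ lies in one of countably many eigenform loci. Either that locus is contained in $S$, or the curve is a component of its intersection with $S$. So $S_1$ is a countable union of bi-algebraic subvarieties. Over $\mathbb C$, each irreducible component of $S_1$ must equal one of them. ∎

### 5.3. Proof of the main theorems

*Proof of Theorem 1.4 for $g=2$.* We may assume $\dim S>0$. By Propositions 3.1, 5.1 and 5.3, all but finitely many of the given points lie in $S_1$. Thus $S=S_1$. Since $S$ is irreducible, it is bi-algebraic. ∎

*Proof of Theorem 1.1.* Each component of the closure is bi-algebraic, so if it is not a point it appears in Proposition 5.2. A Teichmüller curve containing a square-tiled surface is arithmetic. An eigenform locus containing one has square discriminant. ∎

**Remark 5.4.** This also describes how the uncorrected conjecture fails in genus two. An arithmetic point either has period degree two, or has a CM Jacobian with $z_n-z_1$ torsion. So an irreducible $S$ with dense arithmetic points is bi-algebraic, or, by [Ga] and [Ts], its image is dense in a special subvariety of the universal abelian surface.

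## 6. Curves in arbitrary strata

For curves, positivity of the Hodge bundle replaces the computation of Section 4. We make no claim of priority for the following lemma, which is a direct application of Fujita's decomposition.

**Lemma 6.1.** *Let $\mathcal A\to C$ be a polarized abelian scheme over a curve over $\overline{\mathbb Q}$, with no isotrivial factor. For every $s\in C(\overline{\mathbb Q})$ and every non-zero abelian subvariety $B\subset\mathcal A_s$,*
$$h(s)\ll h^+(B)+\log\deg B.$$

*Proof.* After a finite cover, $\mathcal A$ extends to a semi-abelian scheme over a proper integral model of the completion $\bar C$, by Gabber's lemma [De]. Let $\mathcal E$ be its Hodge bundle on $\bar C$.

By [Ko], the real local system of $\mathcal A$ is the sum of a unitary local system and one whose $(1,0)$-part $\mathcal N\subset\mathcal E$ is ample. As the maximal ample subbundle, $\mathcal N$ is defined over $\overline{\mathbb Q}$.

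The restriction of $\mathcal N_s$ to $B$ is non-zero. Otherwise $H_1(B,\mathbb Z)$ would lie in the unitary part, and its elements would have finite monodromy orbits. The theorem of the fixed part would then give an isotrivial factor.

Let $b=\dim B$, and let $\mathcal N_b$ be the image of $\mathcal N\otimes\bigwedge^{b-1}\mathcal E$ in $\bigwedge^b\mathcal E$. This bundle is ample, and its fibre at $s$ restricts non-trivially to $\det\Omega(B)$.

Fix a non-constant function $t$ on $\bar C$, with polar divisor $P$. Choose $a$ so that $\operatorname{Sym}^a\mathcal N_b(-P)$ is generated by finitely many global sections $e_i$. After scaling, $e_i$ and $te_i$ are integral sections of $\operatorname{Sym}^a\bigwedge^b\mathcal E$. We may assume that $s$ is not a pole of $t$. Then some $e_i$ restricts to a non-zero element $\beta\in\det\Omega(B)^{\otimes a}$.

At finite places, the Néron mapping property gives
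$$\max(1,|t(s)|_v)\,\|\beta\|_v\le1.$$
At infinite places, with Faltings' norm on $\beta$, the left side is at most
$$c\,(\deg B)^{a/2}\,(1+\lambda_v(s))^c.$$
Here $\lambda_v\ge0$ is a local height for $\bar C\setminus C$, and we have used the logarithmic growth of the Hodge metric. Taking logarithms and summing over all places gives
$$h(t(s))\le a\,h_F(B)+\tfrac a2\log\deg B+O(1+\log h(s)).$$
Since $h(s)\ll 1+h(t(s))$, the lemma follows. ∎

*Proof of Theorem 1.4 for curves.* By Proposition 3.1, it suffices to show that either $S$ is bi-algebraic or infinitely many of the given points satisfy $h(s)\ll D(s)$.

Pass to a finite cover $C$ of an open subset of $S$ over which the Jacobian is isogenous to $\mathcal A\times A_0$. Here $A_0$ is constant, and $\mathcal A$ is an abelian subscheme with no isotrivial factor. We distinguish two cases.

*The form $\omega$ does not vanish identically on $\mathcal A$.* For all but finitely many of the given points, some element of $\Lambda$ is non-zero on $\mathcal A_s$. So $B$ is a factor of $\mathcal A_s$, and by Theorem 2.2(a) we may choose $B\subset\mathcal A_s$ of small degree. As in Lemma 2.3, $h^+(B)\ll T(s)^{1/2}$. Lemma 6.1 gives $h(s)\ll T(s)^{1/2}$, hence $h(s)\ll D(s)$.

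*The form $\omega$ is pulled back from $A_0$.* Now only finitely many pairs $(B,\sigma)$ occur up to isogeny. Fix one that occurs infinitely often. Membership in the corresponding eigenspace is a closed condition, so on all of $C$ we have
$$\omega=\varphi^*\sum_{j=1}^r y_j(s)\,\eta_j.$$
Here $\varphi$ is a surjection from the Jacobian to $B^r$, the $\eta_j$ are the copies of $\eta$, and $y:C\to\mathbb P^{r-1}$ is a morphism. Choose $r$ minimal. Then $y(C)$ lies in no proper subspace defined over $\sigma(F)$.

Put $w=(\varphi(z_i-z_1))_i$, which is a morphism $C\to(B^r)^{n-1}$. For one of the given points $s$, let $\Lambda'_s\subset F^r$ consist of the homomorphisms $B^r\to B$, up to isogeny, that send every component of $w(s)$ to a torsion point. Then $y(s)\in\mathbb P(\Lambda'_s\otimes_\sigma\mathbb C)$. By Theorem 2.2(b), $\Lambda'_s$ is spanned by vectors of small multiplicative height.

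If $\Lambda'_s\ne F^r$, then $s$ is a zero of a linear form $\sum c_jy_j$ with coefficients in $\sigma(F)$ of small height. By minimality of $r$, this form does not vanish identically on $C$. Its zeros have height $O(1+h(c))$. Hence $h(s)\ll1+\log T(s)$, and so $h(s)\ll D(s)$.

It remains to treat the case where $\Lambda'_s=F^r$ for infinitely many $s$. At these points $w(s)$ is torsion. If $w$ is not constant, the heights $h(s)$ are bounded.

If $w$ is constant, we may multiply $\varphi$ by an integer and assume $w=0$. Every relative period of $\omega$ is then a linear form in $y(s)$ with locally constant coefficients. So $\dim\Pi(S)\le1$, and $S$ is bi-algebraic. ∎

## 7. Notations

| Symbol | Meaning |
|---|---|
| $\mathcal S$, $\Pi(S)$ | stratum with level structure; Zariski closure of the periods along $S$ |
| $D(s)$, $h(s)$, $T(s)$ | degree of $s$, height of $s$, and their product |
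| $B$, $F$, $\Lambda$ | CM factor, its CM field, and the maps $J\to B$ that identify the zeros |
| $\rho$, $h^+$ | length of the shortest period; $\max(1,h_F)$ |
| $R_v$, $\Delta_v$, $w_v$, $\mu_v$ | local invariants of a genus two origami (Section 4.1) |

## References

- [An] Y. André, *Mumford–Tate groups of mixed Hodge structures and the theorem of the fixed part*, Compositio Math. 82 (1992).
- [BT] B. Bakker, J. Tsimerman, *Functional transcendence of periods and the geometric André–Grothendieck period conjecture*, arXiv:2208.05182.
- [Be] F. Benirschke, *Bi-algebraic geometry of strata of differentials in genus zero*, arXiv:2310.07523.
- [Bo] J.-B. Bost, *Périodes et isogénies des variétés abéliennes sur les corps de nombres*, Astérisque 237 (1996).
- [De] P. Deligne, *Le lemme de Gabber*, Astérisque 127 (1985).
- [DM] B. Deroin, C. Matheus, *Non-linear bi-algebraic curves and surfaces in moduli spaces of Abelian differentials*, arXiv:2303.00642.
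- [DDMM] T. Dokchitser, V. Dokchitser, C. Maistret, A. Morgan, *Arithmetic of hyperelliptic curves over local fields*, Math. Ann. 385 (2023).
- [Ga] Z. Gao, *About the mixed André–Oort conjecture: reduction to a lower bound for the pure case*, C. R. Math. 354 (2016).
- [GR1] É. Gaudron, G. Rémond, *Théorème des périodes et degrés minimaux d'isogénies*, Comment. Math. Helv. 89 (2014).
- [GR2] É. Gaudron, G. Rémond, *Polarisations et isogénies*, Duke Math. J. 163 (2014).
- [GR3] É. Gaudron, G. Rémond, *Nombre de petits points sur une variété abélienne*, J. Inst. Math. Jussieu (2025).
- [HP] P. Habegger, J. Pila, *O-minimality and certain atypical intersections*, Ann. Sci. ÉNS 49 (2016).
- [Ja] A. Javanpeykar, *Polynomial bounds for Arakelov invariants of Belyi curves*, Algebra Number Theory 8 (2014).
- [KM] A. Kappes, M. Möller, *Cutting out arithmetic Teichmüller curves in genus two via Theta functions*, arXiv:1504.00470.
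- [KL] B. Klingler, L. Lerer, *Abelian differentials and their periods: the bi-algebraic point of view*, arXiv:2202.06031.
- [Ko] J. Kollár, *Subadditivity of the Kodaira dimension: fibers of general type*, Adv. Stud. Pure Math. 10 (1987).
- [Ma] D. Masser, *Linear relations on algebraic groups*, in New Advances in Transcendence Theory (1988).
- [MW] D. Masser, G. Wüstholz, *Endomorphism estimates for abelian varieties*, Math. Z. 215 (1994), and *Factorization estimates for abelian varieties*, Publ. Math. IHÉS 81 (1995).
- [Mc] C. McMullen, *Dynamics of $\mathrm{SL}_2(\mathbb R)$ over moduli space in genus two*, Ann. of Math. 165 (2007).
- [Mö] M. Möller, *Linear manifolds in the moduli space of one-forms*, Duke Math. J. 144 (2008).
- [OA1] OpenAI, *The E×CM component of Zilber–Pink for curves in $\mathcal A_2$*, preprint, September 2026.
- [OA2] OpenAI, *Effective Zilber–Pink for mixed Shimura varieties*, preprint, December 2026.
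- [Pa] F. Pazuki, *Theta height and Faltings height*, Bull. Soc. Math. France 140 (2012).
- [PS] Y. Peterzil, S. Starchenko, *Definability of restricted theta functions and families of abelian varieties*, Duke Math. J. 162 (2013).
- [SGA1] A. Grothendieck, *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224 (1971).
- [Si] J. Silverman, *Heights and the specialization map for families of abelian varieties*, J. reine angew. Math. 342 (1983).
- [St] M. Stoll, *Uniform bounds for the number of rational points on hyperelliptic curves of small Mordell–Weil rank*, J. Eur. Math. Soc. 21 (2019).
- [Ts] J. Tsimerman, *The André–Oort conjecture for $\mathcal A_g$*, Ann. of Math. 187 (2018).
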